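\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bb}{\mathbf b}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMath0perator{\SL}{SL}
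\DeclareMathOperator{\Cent}{Cent}

\title[Finite packets and endoscopic transfer]{Finite packets and endoscopic transfer for reductive groups over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a finite extension of $\mathbb Q_p$, with no restriction on $p$ or on the ramification of $G$. We attach to every irreducible representation of $G$ a homomorphism from a fixed ramification subgroup of the Weil group to the dual group, and show that it behaves as the restriction of a Langlands parameter should. Each fibre is a union of a bounded number of Bernstein components. The discrete series give exactly the restrictions of the discrete parameters. The projectors onto the fibres are stable and commute with endoscopic transfer. It follows that the discrete series fall into packets of bounded size that are respected by stability and by endoscopy, and that transfer raises the level of a function by at most a constant.
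\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History}

The supercuspidal character table of $\SL_2$ over a $p$-adic field, $p\ne2$, was announced by Sally and Shalika \cite{SS} and proved in detail by Adler, DeBacker, Sally, and Spice \cite{ADSS}. Two features of that table ought to persist for every reductive group. Near the identity, each character is a combination of Fourier transforms of orbits in the Lie algebra. Moreover, the representations fall into sets of two or four whose character sums are stable, and the orbits belonging to one such set have nearly the same eigenvalues.

These sets are $L$-packets. Langlands' conjectures predict that every reductive group has such packets, that their size is bounded, and that endoscopic transfer respects them. For real groups, the infinitesimal character gives a first approximation to the packets: it has finite fibres and is compatible with transfer. For a general $p$-adic group, as far as we know, even such an approximation has been missing. The closest results are the following.
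\begin{itemize}
\item The local Langlands correspondence is known for $\GL_n$ \cite{HT,He} and for classical groups \cite{Ar13}. For tame groups and large $p$, stability and character identities are known for large classes of supercuspidal packets \cite{DR,FKS}.
\item Arthur \cite{Ar96} showed that every group has enough stable virtual characters, and that they transfer to virtual characters. His theorem does not sort the representations into finite sets.
\item Under hypotheses on $p$, the projector onto depth at most $r$ is stable \cite{BKV}, transfer is compatible with depth in many cases \cite{Fe,GV,Oi}, and a Moy--Prasad type determines the deepest ramification quotient of a parameter \cite{CDT}.
\item Fargues and Scholze \cite{FS} attach a semisimple parameter to every irreducible representation. Hansen \cite{Han}, building on Fu \cite{Fu}, proved that the resulting central distributions are stable; see also \cite{KV}. We know of no proof, for general $G$ in characteristic zero, that their map has finite fibres on the discrete series or commutes with endoscopic transfer.
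\end{itemize}

In this paper we construct a substitute for the infinitesimal character, for every group and every $p$. We prove that it has bounded fibres, has the expected image, and commutes with transfer.

\subsection{Outline}

After some preliminaries (\S\S\ref{sec:balls}--\ref{sec:FT}), we prove in \S\ref{sec:cosets} that any coset of a lattice in the Lie algebra can be traded, up to conjugacy, for cosets at bounded distance from finitely many Cartan subalgebras. Such cosets give rise to $K$-types (\S\ref{sec:types}). These $K$-types control every irreducible character on a neighbourhood of each semisimple element, and the neighbourhood does not depend on the representation (\S\ref{sec:chars}). This defines our invariant. It also shows that the associated Bernstein projectors act, near each semisimple element, by truncating a Fourier transform (\S\ref{sec:proj}). Waldspurger's theorem on Fourier transforms then gives compatibility with endoscopy (\S\ref{sec:endo}). We pass to the Galois side in \S\ref{sec:param}, and draw the consequences in \S\ref{sec:packets}.

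Several of the ideas are old. The reduction of nearly nilpotent cosets in \S\ref{sec:cosets}, and the use of intertwining in \S\ref{sec:types}, go back to Howe \cite{Ho} and Harish-Chandra \cite{HC}. Our types are modelled on those of Moy and Prasad \cite{MP}. In the tame case, Kim--Murnaghan \cite{KM} and Spice \cite{Sp} have related, and more precise, expansions of characters. Deducing character identities from descent and Waldspurger's theorem is the method of \cite{DR,FKS}. We use no construction or classification of supercuspidal representations.

\subsection{General notation}

Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$, residual cardinality $q$, and absolute value $|\cdot|$ extended to $\bar F$. Fix a non-trivial additive character $\psi$ of $F$. Write $W_F$ for the Weil group and $I^r$ for its ramification subgroups in the upper numbering.

We use the same letter for an algebraic group and its group of $F$-points, and the corresponding Fraktur letter for the Lie algebra. Throughout, $G$ is connected and reductive, $\widehat G$ is its dual group, and $A_G$ is its maximal split central torus. The connected centralizer of a semisimple element $s$ is $G_s$. Representations are smooth and complex, and $\Theta_\pi$ is the character of $\pi$.

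Fix a non-degenerate, invariant, symmetric form $\pair{\cdot}{\cdot}$ on $\fg$. For a lattice $L\subset\fg$, put $L^\perp=\{\xi:\psi(\pair{\xi}{L})=1\}$.

The letter $c$ denotes a constant, at least $1$, which may change from line to line. It may depend on $G$ and on finitely many tori and group elements that have been fixed. It never depends on a representation, nor on the quantities called $X$, $R$, $u$, and $\rho$.

We often use the following fact. A self-map of a lattice that differs from the identity by a strict contraction is an isometric bijection, and so preserves Haar measure.

\subsection{Results}

By an \emph{endoscopic group} we mean one equipped with an $L$-embedding ${}^LH\to{}^LG$ and a transfer factor. Every endoscopic datum gives one if the derived group of $G$ is simply connected, and the usual passage to a $z$-extension \cite[\S4.4]{LS87} leads to that case. The quasi-split inner form of $G$ is always an endoscopic group.

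\begin{thm}\label{thm:main}
For every sufficiently large $r$ there is a map $\pi\mapsto\tau(\pi)$, from irreducible representations of $G$ to $\widehat G$-conjugacy classes of homomorphisms $I^r\to\widehat G$, with the following properties.
\begin{enumerate}[(a)]
\item The map is unchanged by unramified twists. If $\pi$ is a subquotient of a representation parabolically induced from an irreducible $\sigma$, then $\tau(\pi)$ is the image of $\tau(\sigma)$. If $G$ is a torus or $\GL_n$, then $\tau(\pi)$ is the restriction of the Langlands parameter of $\pi$.
\item There is an $N$ such that every fibre is a union of at most $N$ Bernstein components.
\item The classes $\tau(\pi)$, with $\pi$ in the discrete series, are exactly the restrictions to $I^r$ of the discrete Langlands parameters. Each of them is attained by a supercuspidal representation.
\item Let $H$ be an endoscopic group, and let $r$ be large enough for $H$ also. Write $E_\tau$ for the Bernstein projector onto the fibre over $\tau$, and $E^H_\tau$ for the sum of the projectors $E_{\tau'}$ of $H$ with $\tau'$ mapping to $\tau$. If $f\in\Cc(G)$ and $f'\in\Cc(H)$ match, then so do $E_\tau*f$ and $E^H_\tau*f'$.
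\end{enumerate}
\end{thm}

Part (d) is the main point. Taking for $H$ the quasi-split form, we see that the $E_\tau$ span an algebra of stable distributions in the Bernstein centre. Thus (d) proves, for functions of $\tau$, the conjectures on the stable centre and its transfer discussed in \cite{BKV0,Hai}.

We use Arthur's space of elliptic tempered virtual characters, with its elliptic inner product \cite{Ar93,Ar96}.

\begin{cor}\label{cor:packets}
There is an $N$ such that the irreducible, elliptic, tempered representations of $G$ are partitioned into \emph{packets} of at most $N$ elements, with the following properties.
\begin{enumerate}[(a)]
\item The component in each packet of a stable, elliptic virtual character is stable. Every discrete-series representation occurs in a stable virtual character supported in its own packet.
\item Let $H$ be an elliptic endoscopic group. The transfer of a stable, elliptic virtual character supported in one packet of $H$ is supported in one packet of $G$.
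\end{enumerate}
\end{cor}

Fix lattices $\Lambda\subset\fg$ and $\Lambda'\subset\fh$, and put $K_n=\exp(\varpi^n\Lambda)$ and $K'_n=\exp(\varpi^n\Lambda')$ for large $n$.

\begin{cor}\label{cor:level}
There is an integer $n_0$ such that, for all $n\ge n_0$, every $K_n$-bi-invariant $f\in\Cc(G)$ matches a $K'_{n+n_0}$-bi-invariant function on $H$.
\end{cor}

These results fall short of the local Langlands correspondence itself. We determine the parameter only on $I^r$, with $r$ depending on $F$ and $G$, and our packets are expected to be unions of several $L$-packets. We do not compare $\tau(\pi)$ with the parameter of \cite{FS}.

\section{Balls}\label{sec:balls}

\begin{notn}
Let $\mathsf X$ be the character lattice of a maximal torus of $G$ over $\bar F$, and let $W$ be the Weyl group. Put $V=\mathsf X\otimes\bar F$. Give $V$ the supremum norm $\|\cdot\|$ for a basis of $\mathsf X$. This norm does not depend on the basis, so it is $W$-invariant.

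An element $X$ of a Cartan subalgebra gives the linear form $\lambda\mapsto\pair{X}{d\lambda(1)}$ on cocharacters, hence a point of $V/W$. Passing to semisimple parts, we obtain a continuous map
\[
\inv\colon\fg\to V/W .
\]
\end{notn}

There are finitely many conjugacy classes of maximal tori in $G$. Fix a finite Galois extension $E/F$ that splits them all. Then $\inv$ takes its values in $(\mathsf X\otimes E)/W$.

\begin{defn}
A \emph{$\rho$-ball} is the image in $V/W$ of a closed ball of radius $\rho$ in $V$. For a $\rho$-ball $\bb$, put $\fg[\bb]=\inv^{-1}(\bb)$. If $\bb$ is the ball of radius $u$ about $0$, then we write $\fg(u)$ instead.
\end{defn}

Since the norm is ultrametric, the $\rho$-balls partition $V/W$. The sets $\fg[\bb]$ are open and closed, and are unions of stable classes.

Fix any norm $|\cdot|$ on $\fg$. If $|Y|\le u$, then $Y\in\fg(cu)$. Conversely, every element of $\fg(u)$ is conjugate to one of norm at most $cu$. Indeed, its semisimple part can be moved into one of finitely many Cartan subalgebras, and then its nilpotent part can be made arbitrarily small.

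Let $M$ be a connected reductive subgroup of maximal rank in $G$, or an endoscopic group of one. Its Lie algebra inherits a form from $\fg$, and each $\rho$-ball for $M$ maps onto a $\rho$-ball for $G$. If $\bb$ is a ball for $G$, then $\fm[\bb]$ denotes the union of the sets $\fm[\bb']$, with $\bb'$ mapping to $\bb$. There are at most $|W|$ such $\bb'$.

\section{Fourier transforms and orbital integrals}\label{sec:FT}

For $h\in\Cc(\fg)$, put $\hat h(\xi)=\int h(Y)\psi(\pair{\xi}{Y})\,dY$, using the self-dual measure. Two test functions, on $\fg$ or on $G$, are \emph{equivalent}, written $h\equiv h'$, if they have the same regular semisimple orbital integrals. We use two standard facts.
\begin{itemize}
\item Each $\Theta_\pi$ is a locally integrable function, and every invariant distribution takes the same value on equivalent functions \cite{HC}. In particular, the Fourier transform preserves equivalence.
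\item If $\Theta_\pi(f)=0$ for all irreducible $\pi$, then $f\equiv0$ \cite{Ka}.
\end{itemize}

\begin{defn}
Let $\bb$ be a $\rho$-ball for $G$, and let $M$ be as in \S\ref{sec:balls}. For $h\in\Cc(\fm)$, define $h_\bb\in\Cc(\fm)$ by
\[
\widehat{h_\bb}=1_{\fm[\bb]}\cdot\hat h .
\]
\end{defn}

Then $h=\sum_\bb h_\bb$ is a finite sum, and $h\equiv h'$ implies $h_\bb\equiv h'_\bb$.

Fix $u_G>0$ so small that $\exp$ is an equivariant, measure-preserving homeomorphism from $\fg(u_G)$ onto an open and closed subset of $G$. We use it to regard functions on $\fg(u_G)$ as functions on $G$.

Let $s\in G$ be semisimple. For small $u$, the map $(g,Y)\mapsto gse^Yg^{-1}$ on $G\times\fg_s(u)$ is a submersion. Suppose that the orbital integrals of $h\in\Cc(\fg_s)$ are supported in $\fg_s(u)$. Then there is an $\iota_s(h)\in\Cc(G)$, unique up to equivalence, such that
\[
\int_G\Theta(x)\,\iota_s(h)(x)\,dx=\int_{\fg_s(u)}\Theta(se^Y)\,h(Y)\,dY
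\]
for all invariant, locally integrable $\Theta$. Every test function supported in the image of the submersion is equivalent to some $\iota_s(h)$ with $h\in\Cc(\fg_s(u))$.

\section{Cosets in the Lie algebra}\label{sec:cosets}

For a lattice $L\subset\fg$ and $\xi\in\fg$, write $[\xi+L]$ for the equivalence class of the characteristic function of $\xi+L$, divided by its volume. By Weyl's integration formula, a linear relation among such classes is the same as a relation among the averages, over the cosets, of all bounded invariant functions. It suffices to test functions that are locally constant on the regular semisimple set.

\begin{lemma}\label{lem:slice}
Let $M\subset G$ be connected reductive of maximal rank, and let $\pr\colon\fg\to\fm$ be the orthogonal projection. For each lattice $L\subset\fg$ there is an $\varepsilon>0$ with the following property. If $\zeta\in\fm$, and $\ad\zeta$ is invertible on $\fm^\perp$ with inverse of norm at most $\varepsilon$, then each bounded invariant function on $\fg$ has the same average over $\zeta+L$ as over $\zeta+\pr(L)$.
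\end{lemma}

\begin{proof}
For $x\in L$, put $\delta=\pr(x)$ and $v=x-\delta$, and define $Z\in\fm^\perp$ by $[Z,\zeta]=v$. Then
\[
\Ad(e^Z)(\zeta+\delta)-\zeta=x+\sum_{n\ge1}(\ad Z)^n\Bigl(\frac{\delta}{n!}+\frac{v}{(n+1)!}\Bigr).
\]
As a function of $x$, the last sum has Lipschitz constant at most $c\varepsilon$. So, for small $\varepsilon$, the right-hand side is a measure-preserving bijection of $L$. The result follows, because $\delta$ is uniformly distributed in $\pr(L)$.
\end{proof}

\begin{prop}\label{prop:cosets}
For each lattice $L\subset\fg$ there are a finite set $\cT$ of Cartan subalgebras, and lattices $L^-\subset L^+$, such that every class $[\xi+L]$ is a finite convex combination of classes
\[
[X+\delta+L^-],\qquad X\in\ft\in\cT,\quad\delta\in L^+ .
\]
\end{prop}

\begin{proof}
Call such a combination \emph{good}. We may always enlarge $\cT$ and $L^+$, and, by subdividing cosets, shrink $L^-$. By scaling and subdividing, it suffices to prove the result for one lattice $L$. We argue by induction on $\dim G$. Splitting off the centre, we may assume that $G$ is semisimple.

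Let $S$ be a maximal split torus, and let $K$ be the stabilizer of a special vertex in its apartment. Take $L$ to be $K$-stable and the direct sum of its intersections with the weight spaces of $S$; a Moy--Prasad lattice at the vertex will do. Use the norm whose unit ball is $L$.

We claim that each $\eta$ with $|\eta|=1$ has a neighbourhood $U$ in the unit sphere such that one of the following holds for all large $n$ and all $\xi\in\varpi^{-n}U$.
\begin{enumerate}[(i)]
\item $[\xi+L]$ is a convex combination of classes $[\xi'+L]$ with $|\xi'|<|\xi|$.
\item $[\xi+L]$ is good, for data depending only on $\eta$.
\end{enumerate}
The unit sphere is compact, and cosets of bounded norm are good. So the proposition follows from the claim by induction on $|\xi|$.

\emph{Suppose that $\eta$ is nilpotent.} Let $\lambda$ be a Jacobson--Morozov cocharacter for $\eta$, with weight spaces $\fg_i$. Then $\eta\in\fg_{\ge2}$ and $\fg_{\ge1}\subset[\fg,\eta]$. These properties are preserved if we conjugate $\lambda$ by its own parabolic subgroup. By the Iwasawa decomposition, we may therefore conjugate $\eta$ by $K$ and assume that $\lambda$ takes values in $S$.

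Put $a=\lambda(\varpi)$ and $L'=L+\Ad(a)^{-1}L$. Since $L$ is graded, we have $L'=L+(L'\cap\fg_{\ge1})$ and $|\Ad(a)\eta|\le q^{-2}$. For $v\in L'\cap\fg_{\ge1}$, choose $Z$ with $[Z,\eta]=v$ and $|Z|\le c$. If $\xi=\varpi^{-n}\eta'$ with $\eta'\in U$, then
\[
\Ad(e^{\varpi^nZ})\xi=\xi+v+[Z,\eta'-\eta]+O(q^{-n}).
\]
For small $U$ and large $n$, this lies in $\xi+v+L$, and $e^{\varpi^nZ}\in K$. So all the $L$-cosets in $\xi+L'$ are conjugate, and
\[
[\xi+L]=[\xi+L']=[\Ad(a)\xi+\Ad(a)L'].
\]
The last coset is a union of $L$-cosets. Its elements have norm at most $q^{n-1}$ if $U$ is small and $n$ is large. This gives (i).

\emph{Suppose that $\eta$ is not nilpotent.} Let $M$ be the connected centralizer of its semisimple part, so that $\dim M<\dim G$. Choose a compact open neighbourhood $U_M$ of $\eta$ in $\fm$ on which $\ad$ is invertible on $\fm^\perp$. The set $\Ad(K)U_M$ is a neighbourhood of $\eta$ in $\fg$, so we may assume that $\xi\in\varpi^{-n}U_M$.

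By induction, we have in $\fm$ a relation
\begin{equation}\label{eq:inM}
[\xi+\pr(L)]=\sum_ia_i\,[\xi_i+L_M^-],\qquad a_i>0,\quad\xi_i=X_i+\delta_i .
\end{equation}
Here $X_i$ lies in one of finitely many Cartan subalgebras, and $\delta_i$ is bounded. For large $n$ and $\zeta\in\xi+\pr(L)$, all eigenvalues of $\ad\zeta$ on $\fm^\perp$ have absolute value greater than $t=q^n/c$. This is an $M$-invariant, open and closed condition on $\zeta$. As $a_i>0$, it holds for each $\xi_i$.

Adding a matrix with entries of absolute value at most $t$ to a diagonal matrix does not change the number of eigenvalues of absolute value at most $t$, as one sees from Newton polygons. So, for large $n$, the eigenvalues of $\ad X_i$ on $\fm^\perp$ also exceed $t$ in absolute value. Hence the inverse of $\ad\xi_i$ on $\fm^\perp$ has norm at most $cq^{-n}$.

Fix a lattice $L_\perp\subset\fm^\perp$. For large $n$, Lemma \ref{lem:slice} applies to $(\xi,L)$ and to each $(\xi_i,L_M^-\oplus L_\perp)$. It turns \eqref{eq:inM} into
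\[
[\xi+L]=\sum_ia_i\,[\xi_i+(L_M^-\oplus L_\perp)].
\]
This gives (ii).
\end{proof}

\section{$K$-types}\label{sec:types}

\subsection{Types and their balls}

\begin{defn}
A \emph{type of radius $\rho$} is a pair $(\fj,\xi)$, where $\fj\subset\fg(u_G)$ is a compact open additive subgroup and $\xi\in\fg$, such that
\begin{itemize}
\item $J=\exp\fj$ is a group;
\item $\chi_\xi\colon e^Z\mapsto\psi(\pair{\xi}{Z})$ is a character of $J$; and
\item $\xi+\fj^\perp\subset\fg[\bb]$ for some $\rho$-ball $\bb$, called the \emph{ball of the type}.
\end{itemize}
A representation \emph{contains} the type if its restriction to $J$ contains $\chi_\xi$.
\end{defn}

\begin{lemma}\label{lem:assoc}
Any two types of radius $\rho$ contained in one irreducible representation have the same ball.
\end{lemma}

\begin{proof}
Call the types $(\fj,\xi)$ and $(\fj',\xi')$. By irreducibility, some $g\in G$ intertwines $\chi_\xi$ and $\chi_{\xi'}$. Thus $\xi-\Ad(g)\xi'$ lies in
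\[
(\fj\cap\Ad(g)\fj')^\perp=\fj^\perp+\Ad(g)\fj'^\perp .
\]
So $\xi+\fj^\perp$ meets $\Ad(g)(\xi'+\fj'^\perp)$.
\end{proof}

\subsection{Types attached to a Cartan subalgebra}

We need types whose radius is bounded independently of $\xi$. The roots of $\xi$ may have very different sizes, so we weight each root space separately.

\begin{notn}\label{notn:norms}
Fix a maximal torus $T$, and a basis of $\fg\otimes E$ consisting of root vectors and elements of $\ft$. For $Z\in\fg$, and $\alpha$ a root or $0$, let $|Z_\alpha|$ be the supremum norm of the $\alpha$-component of $Z$. Put $|Z|=\max_\alpha|Z_\alpha|$.

Given $X\in\ft$ and $A>0$, put
\[
m_\alpha=\max(1,|\alpha(X)|/A)^{1/2},\qquad
|Z|_+=\max_\alpha m_\alpha|Z_\alpha|,\qquad
|Z|_-=\max_\alpha|Z_\alpha|/m_\alpha .
\]
Write $\fg=\fm_X\oplus\fn_X$, where $\fm_X$ collects the $\alpha$ with $|\alpha(X)|\le A$, and $\fn_X$ collects the others. This decomposition is defined over $F$. The three norms agree on $\fm_X$.
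\end{notn}

We have $m_{-\alpha}=m_\alpha$ and $m_{\alpha+\beta}\le m_\alpha m_\beta$. Hence
\begin{equation}\label{eq:norms}
|[Z,Z']|_+\le c|Z|_+|Z'|_+,\quad
|[Z,\delta]|_-\le c|Z|_+|\delta|_-,\quad
|\pair{\delta}{Z}|\le c|\delta|_-|Z|_+ .
\end{equation}
Also
\begin{equation}\label{eq:adX}
|[Z,X]|_-\le A|Z|_+,\qquad\text{with equality for $Z\in\fn_X$.}
\end{equation}
Both weighted norms are multiples of $|\cdot|$ on each Galois orbit of root spaces. So the annihilator of the $|\cdot|_-$-ball of radius $R$ lies between the $|\cdot|_+$-balls of radii $1/(cR)$ and $c/R$, and the same holds with the signs exchanged. None of these constants depends on $X$ or $A$.

\begin{lemma}\label{lem:hensel}
Let $C\ge1$, and let $Q$ be sufficiently large in terms of $C$. Suppose that $R>0$, $A=QR$, $X\in\ft$, and $|\delta_0|_-,|\delta|_-\le CR$.
\begin{enumerate}[(a)]
\item We have $X+\delta_0+\delta=\Ad(k)(X+\delta_0+\delta')$ for some $k\in G$ preserving $|\cdot|$, and some $\delta'\in\fm_X$ with $|\delta'|\le|\delta|_-$.
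\item The point $\inv(X+\delta)$ lies in the ball of radius $cA$ about $\inv(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta=\delta_\fm+\delta_\fn$, and define $Z\in\fn_X$ by $[Z,X]=\delta_\fn$. By \eqref{eq:adX}, we have $|Z|\le|Z|_+=|\delta_\fn|_-/A\le C/Q$. So $e^Z$ is defined, and preserves $|\cdot|$. By \eqref{eq:norms},
\[
\Ad(e^{-Z})(X+\delta_0+\delta)=X+\delta_0+\delta_\fm+\delta_1,
\]
where
\[
|\delta_1|_-\le c|Z|_+CR=(cC/Q)\,|\delta_\fn|_-\le\tfrac12|\delta_\fn|_- .
\]
Replace $\delta$ by $\delta_\fm+\delta_1$ and repeat. The process converges, and proves (a).

For (b), apply (a) with $\delta_0=0$ to reduce to $\delta\in\fm_X$. Now $\fm_X$ is one of finitely many reductive subalgebras containing $\ft$. Write $X=X_0+X_1$, with $X_0$ in the centre of $\fm_X$ and $X_1$ in its derived algebra. The roots of $\fm_X$ are at most $A$ on $X_1$, so $|X_1+\delta|\le cA$. Hence the semisimple part of $X+\delta$ is conjugate over $\bar F$ to $X_0+X_2$, with $X_2\in\ft\otimes\bar F$ and $|X_2|\le cA$.
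\end{proof}

\begin{lemma}\label{lem:type}
Let $C\ge1$. For every sufficiently large $Q$ there is an $R_0$ such that the following hold for $R\ge R_0$ and $A=QR$. Let $X\in\ft$ and $|\xi-X|\le CR$. Let $\fj$ be a lattice lying between the $|\cdot|_+$-balls of radii $1/(CR)$ and $C/R$.
\begin{enumerate}[(a)]
\item On triples with $|Z_i|_+\le C/R$, the function
\[
B=\log(e^{Z_1}e^{Z_2}e^{Z_3})-Z_1-Z_2-Z_3
\]
has Lipschitz constant at most $c/R$ for $|\cdot|_+$, takes values in $\fj$, and satisfies $\psi(\pair{\xi}{B})=1$.
\item The pair $(\fj,\xi)$ is a type of radius $cA$, whose ball contains $\inv(X)$.
\end{enumerate}
Here $c$ may depend on $C$.
\end{lemma}

\begin{proof}
The term of degree $n\ge2$ in the Campbell--Hausdorff series is a combination of $n$-fold brackets, with coefficients of absolute value at most $c^n$. By \eqref{eq:norms}, its norm $|\cdot|_+$ is at most $(c/R)^n$, and the Lipschitz bound follows in the same way.

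By \eqref{eq:norms} and \eqref{eq:adX},
\[
|\pair{\xi}{[Z,Z']}|=|\pair{[\xi,Z]}{Z'}|\le cA|Z|_+|Z'|_+ .
\]
So $|\pair{\xi}{B}|\le cA/R^2=cQ/R$. This proves (a) for large $R$.

By (a), $\exp\fj$ is a group and $\chi_\xi$ is a character of it. Finally, $\xi+\fj^\perp$ lies in the $|\cdot|_-$-ball of radius $cR$ about $X$, so Lemma \ref{lem:hensel}(b) applies.
\end{proof}

\section{Characters near a semisimple element}\label{sec:chars}

\begin{prop}\label{prop:family}
Let $s\in G$ be semisimple. There are $u_s>0$ and $c_s\ge1$ with the following property. For $0<u\le u_s$ and $\rho\ge c_s/u$, there are sets $\cF_\bb\subset\Cc(\fg_s(c_su))$, indexed by the $\rho$-balls for $G$, such that:
\begin{enumerate}[(a)]
\item every $h\in\Cc(\fg_s(u))$ is equivalent to a linear combination of members of $\bigcup_\bb\cF_\bb$;
\item if $h\in\cF_\bb$, then $\hat h$ is supported in $\fg_s[\bb]$;
\item if $h\in\cF_\bb$, $\pi$ is irreducible, and $\Theta_\pi(\iota_s(h))\ne0$, then $\pi$ contains a type of radius $\rho$ with ball $\bb$;
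\item modulo equivalence, the span of $\cF_\bb$ has finite dimension, bounded independently of $\bb$.
\end{enumerate}
If $s=1$, then each $h\in\cF_\bb$ is a positive multiple of the idempotent attached to a type of Lemma \ref{lem:type} with ball $\bb$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:cosets} to $G_s$, and scale. We obtain a finite set $\cT$ of Cartan subalgebras of $\fg_s$ and a constant $C_0$, such that the following holds for every $R\in|F^\times|$. A test function on $\fg_s$ that is invariant under translations of norm at most $C_0R$ is equivalent to a combination of classes
\begin{equation}\label{eq:classes}
[\xi+L_\ft(R)],\qquad\xi=X+\delta_0,\quad X\in\ft\in\cT,\quad\delta_0\in\fg_s,\quad|\delta_0|\le C_0R .
\end{equation}
Here $L_\ft(R)$ is the ball of radius $R$ in $\fg_s$ for the norm $|\cdot|$ attached to $\ft$.

By \S\ref{sec:balls}, each $h\in\Cc(\fg_s(u))$ is equivalent to a function supported in the ball of radius $cu$. Choose $R$, within a constant factor of $1/u$, so that the Fourier transforms of all such functions have the invariance just mentioned. Choose $C\ge C_0$ large in terms of $s$ and $\cT$. Then choose $Q$ so that Lemmas \ref{lem:hensel} and \ref{lem:type} apply in $G$ and in $G_s$, and put $A=QR$. We take $u_s$ so small that $R$ is as large as needed below.

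Fix $\ft$, $X$, and $\xi$ as in \eqref{eq:classes}. Write $\fg=\fg_s\oplus\fr$, with $\fr=\fg_s^\perp$. Put
\[
D=\{\delta\in\fg_s:|\delta|_-\le R\},\qquad
\fj_\fr=\{Z\in\fr:|Z|_+\le1/R\}.
\]
Let $\fj_s$ be the annihilator of $D$ in $\fg_s$, and put $\fj=\fj_s\oplus\fj_\fr$. By Lemma \ref{lem:type}, $(\fj,\xi)$ is a type of radius $cQR$. This is at most $\rho$ if $c_s$ is large. Let $\bb$ be the $\rho$-ball of the type, and put into $\cF_\bb$ the function
\[
h(Y)=\psi(-\pair{\xi}{Y})\,1_{\fj_s}(Y).
\]
It is supported in $\fg_s(c_su)$ if $c_s$ is large. For $s=1$, it is a multiple of the idempotent attached to $\chi_\xi$.

The function $\hat h$ is a multiple of the characteristic function of $\xi+D\subset\xi+\fj^\perp$. This gives (b). By Lemma \ref{lem:hensel}(a) for $G_s$, all the cosets of $L_\ft(R)$ in $\xi+D$ are conjugate. Thus $[\xi+D]=[\xi+L_\ft(R)]$, which gives (a).

For a fixed $\bb$, the element $X$ lies in a union of at most $|W|$ balls of radius $\rho$ in $\ft$. So the number of cosets \eqref{eq:classes} that arise is at most $c(\rho/R)^{\dim\fg}$. This gives (d).

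It remains to prove (c). The operator $\Ad(s)^{-1}-1$ is invertible on $\fr$. It and its inverse are polynomials in $\Ad(s)$, and so are bounded for $|\cdot|_+$ independently of $X$. Put $\fj'=(\Ad(s)^{-1}-1)^{-1}\fj_\fr$. For $Y\in\fj_s$ and $Y'\in\fj'$, define $Z$ by
\[
e^{Y'}se^Ye^{-Y'}=se^Z .
\]
Then $Z=Y+(\Ad(s)^{-1}-1)Y'+B$, with $B$ as in Lemma \ref{lem:type}(a). Hence $(Y,Y')\mapsto Z$ is a bijection $\fj_s\times\fj'\to\fj$ that multiplies Haar measure by a constant. Since $\xi$ is orthogonal to $\fr$, we also have $\psi(\pair{\xi}{Z})=\psi(\pair{\xi}{Y})$. By the conjugation invariance of $\Theta_\pi$, the number $\Theta_\pi(\iota_s(h))$ is therefore a positive multiple of
\[
\int_\fj\Theta_\pi(se^Z)\,\psi(-\pair{\xi}{Z})\,dZ
=\tr\Bigl(\pi(s)\int_J\overline{\chi_\xi(j)}\,\pi(j)\,dj\Bigr).
\]
If this is not zero, then $\pi$ contains $\chi_\xi$.
\end{proof}

Take $s=1$, and put $\rho_0=c_1/u_1$. An irreducible character is non-zero on the characteristic function of a small enough lattice. So, by (a) and (c), every irreducible representation contains a type of radius $\rho_0$.

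\begin{defn}\label{defn:ball}
For $\rho\ge\rho_0$ and $\pi$ irreducible, the \emph{ball of $\pi$}, written $\bb(\pi)$, is the ball of any type of radius $\rho$ that $\pi$ contains.
\end{defn}

This is well defined by Lemma \ref{lem:assoc}, and it is compatible with increasing $\rho$. We decrease $u_s$, if necessary, so that $\iota_s$ is defined for $\fg_s(c_su_s)$.

\begin{cor}\label{cor:local}
Let $u\le u_s$, $\rho\ge\max(\rho_0,c_s/u)$, and $h\in\Cc(\fg_s(u))$. Then the orbital integrals of $h_\bb$ are supported in $\fg_s(c_su)$, and, for irreducible $\pi$,
\[
\Theta_\pi(\iota_s(h_\bb))=
\begin{cases}\Theta_\pi(\iota_s(h)),&\bb=\bb(\pi)\\0,&\text{otherwise.}\end{cases}
\]
\end{cor}

\begin{proof}
Write $h\equiv\sum a_ih_i$ as in Proposition \ref{prop:family}(a). By (b), the function $h_\bb$ is equivalent to the sum of those terms with $h_i\in\cF_\bb$. Now apply (c).
\end{proof}

\section{Projectors}\label{sec:proj}

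From now on, $\rho$ is large. Each statement may impose a new lower bound on it, but this happens only finitely often.

\subsection{Parabolic induction}

For a parabolic subgroup $P=MN$, write $f_P$ and $h_P$ for the usual constant terms on $M$ and $\fm$.

\begin{prop}\label{prop:induction}
If $\sigma$ is an irreducible representation of $M$, and $\pi$ is an irreducible subquotient of the induced representation $i_P^G\sigma$, then $\bb(\sigma)$ maps to $\bb(\pi)$.
\end{prop}

\begin{proof}
Fix a small $u$, and take $s=1$ and $\bb=\bb(\pi)$. There is an $h\in\cF_\bb$ with $\Theta_\pi(h)\ne0$. Since $h$ is a positive multiple of an idempotent, the character of $i_P^G\sigma$ is positive on $h$. That is, $\Theta_\sigma(h_P)>0$.

The function $h_P$ is supported in $\fm(cu)$. Its Fourier transform is $(\hat h)_P$, which is supported in $\fm[\bb]$. So $h_P$ is the sum of the $(h_P)_{\bb'}$ with $\bb'$ mapping to $\bb$. By Corollary \ref{cor:local} for $M$, one of these $\bb'$ is $\bb(\sigma)$.
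\end{proof}

Unramified twists do not change the types in a representation. Hence $\bb(\pi)$ is constant on Bernstein components.

\begin{defn}
Let $E_\bb$ be the idempotent of the Bernstein centre that acts by $1$ on the irreducible representations with ball $\bb$, and by $0$ on the others. If $M$ is a Levi subgroup or an endoscopic group, then $E_\bb^M$ denotes the sum of the $E_{\bb'}$ for $M$, with $\bb'$ mapping to $\bb$.
\end{defn}

By Proposition \ref{prop:induction}, Corollary \ref{cor:local}, and Kazhdan's theorem, we have
\begin{equation}\label{eq:constant}
(E_\bb*f)_P\equiv E_\bb^M*f_P
\end{equation}
and
\begin{equation}\label{eq:radial}
E_\bb*\iota_s(h)\equiv\iota_s(h_\bb)\qquad\text{for $h\in\Cc(\fg_s(u))$, $u\le u_s$, $\rho\ge c_s/u$.}
\end{equation}
The second formula is our analogue of Harish-Chandra's formula for the radial part of an invariant differential operator. The constants for $s$ also work for $zs$, with $z\in A_G$.

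\subsection{Compact elements}\label{sec:cover}

Let $G^{\mathrm c}$ be the open and closed set of elements that are compact modulo $A_G$. It contains the elliptic regular elements.

Let $\omega$ be a semisimple conjugacy class over $\bar F$. For small $u$, let $\mathcal N(\omega,u)$ be the set of classes of elements $te^Y$. Here $t\in\omega$ lies in a maximal torus over $\bar F$, and $Y$ lies in its Lie algebra, with $\|\inv Y\|\le u$. Any two of these sets are nested or disjoint. Write $G(\omega,u)$ for the set of elements of $G$ whose semisimple part lies in $\mathcal N(\omega,u)$.

If $u$ is small in terms of $\omega$, then $t$ is determined by $te^Y$, and so is rational when $te^Y$ is. Hence $G(\omega,u)$ is the disjoint union of the sets of conjugates of $s\exp\fg_s(u)$. Here $s$ runs over representatives of the finitely many $G$-classes in $\omega\cap G$. The same holds for the preimage $H(\omega,u)$ of $\mathcal N(\omega,u)$ in an endoscopic group $H$.

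The semisimple classes that meet $G^{\mathrm c}$ form a compact set modulo $A_G$. Thus, however small a radius $u(\omega)$ we prescribe for each $\omega$, the $A_G$-translates of finitely many sets $G(\omega,u(\omega))$ cover $G^{\mathrm c}$. Keeping only the maximal ones makes the cover disjoint. The same argument covers $G^{\mathrm c}$ and its preimage in $H$ simultaneously. This compactness is what allows one $\rho$ to serve for all $s$.

The next lemma is a special case of a result of Dat \cite{Dat}. We include the short proof.

\begin{lemma}\label{lem:compact}
We have $1_{G^{\mathrm c}}\cdot(E_\bb*f)\equiv E_\bb*(1_{G^{\mathrm c}}\cdot f)$.
\end{lemma}

\begin{proof}
Suppose that $f$ is supported in $G^{\mathrm c}$. By \eqref{eq:radial} and the cover above, the orbital integrals of $E_\bb*f$ are supported there too.

The complement of $G^{\mathrm c}$ is a disjoint union of open and closed sets $G_P$, indexed by the proper standard parabolic subgroups $P=MN$. Here $G_P$ consists of the conjugates of $M^+$, the set of elements of $M^{\mathrm c}$ that strictly contract $N$. Test functions $f$ on $G_P$ correspond to test functions $f_M$ on $M^+$, in such a way that both have the same integral against invariant functions on $G$. By Casselman's theorem \cite{Ca}, we have $\Theta_\pi(f)=\Theta_{\pi_N}(f_M)$, where $\pi_N$ is the Jacquet module.

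By Proposition \ref{prop:induction} and the compatibility of cuspidal support with Jacquet modules, $\Theta_\pi(E_\bb*f)=\Theta_{\pi_N}(E^M_\bb*f_M)$. By \eqref{eq:radial} for $M$, the function $E^M_\bb*f_M$ is equivalent to one supported in $M^+$. So $E_\bb*f$ is equivalent to a function supported in $G_P$.
\end{proof}

\subsection{Finiteness}

\begin{prop}\label{prop:finite}
Fix $\rho$. There is an $N$ such that, for every $\rho$-ball $\bb$,
\begin{enumerate}[(a)]
\item at most $N$ irreducible, elliptic, tempered representations have ball $\bb$ and a given central character $\zeta$ on $A_G$; and
\item at most $N$ Bernstein components have ball $\bb$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the virtual characters whose constituents all have ball $\bb$ and central character $\zeta$ on $A_G$. By \S\ref{sec:cover}, their restrictions to $G^{\mathrm c}$ are determined by their values on the functions $\iota_s(h)$, for $s$ in a fixed finite set. By Corollary \ref{cor:local}, we may replace $h$ by $h_\bb$. By Proposition \ref{prop:family}(d), these restrictions therefore span a space of bounded dimension.

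Arthur \cite{Ar93} gives a basis of the elliptic virtual characters whose restrictions to the elliptic set are linearly independent. Each basis element is a combination of the constituents of one representation induced from the discrete series. So it has at most $|W|$ constituents, all with the same ball. Every irreducible, elliptic, tempered representation occurs in one of them. This proves (a).

For (b), it suffices by Proposition \ref{prop:induction} to count supercuspidal representations of Levi subgroups, up to unramified twist. We may take the Levi subgroup to be $G$. The types of Proposition \ref{prop:family} show that $\bb$ determines $\zeta$ on a fixed open subgroup of $A_G$. So, up to unramified twist, there are boundedly many possibilities for $\zeta$. Now apply (a).
\end{proof}

\section{Endoscopic transfer}\label{sec:endo}

Let $H$ be an endoscopic group of $G$, with transfer factor $\Delta$. Functions $f$ and $f'$ \emph{match} if
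\begin{equation}\label{eq:match}
SO_\gamma(f')=\sum_\delta\Delta(\gamma,\delta)\,O_\delta(f)
\end{equation}
for all strongly $G$-regular $\gamma\in H$. The orbital integrals are normalized by the Weyl discriminant. Matching on Lie algebras is defined similarly.

We use the following theorem of Waldspurger \cite{Wa97,Wa06}, which rests on Ng\^o's fundamental lemma \cite{Ng} and holds for every $p$-adic field. Every test function on $G$ or $\fg$ has a matching function. Moreover, there is a fourth root of unity $\kappa$ such that, if $h\in\Cc(\fg)$ matches $h'\in\Cc(\fh)$, then $\kappa\hat h$ matches $\widehat{h'}$.

\begin{lemma}\label{lem:Lie}
Let $M$ be $G$ or some $G_s$, and let $M'$ be an endoscopic group of $M$. If $h\in\Cc(\fm)$ matches $h'\in\Cc(\fm')$, then $h_\bb$ matches $h'_\bb$. In particular, if all stable orbital integrals of $h$ vanish, then so do those of $h_\bb$.
\end{lemma}

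\begin{proof}
Corresponding elements of $\fm$ and $\fm'$ have the same image in $V/W$. So $\kappa1_{\fm[\bb]}\hat h$ matches $1_{\fm'[\bb]}\widehat{h'}$. Now apply the Fourier transform three more times. For the last statement, take $M'$ to be the quasi-split form and $h'=0$.
\end{proof}

\begin{lemma}\label{lem:localmatch}
For each semisimple class $\omega$ there is a $u(\omega)>0$ with the following property. Let $\rho$ be large in terms of $\omega$. If $f$ and $f'$ match, and are supported in $G(\omega,u(\omega))$ and $H(\omega,u(\omega))$, then $E_\bb*f$ matches $E^H_\bb*f'$. The same constants work for all $A_G$-translates of $\omega$.
\end{lemma}

\begin{proof}
We recall the descent theorem of Langlands and Shelstad \cite[\S1, Theorem 1.6.A]{LS90}. Let $u'$ be small in terms of $\omega$. Every strongly $G$-regular element of $H(\omega,u')$ is stably conjugate to some $\gamma=\epsilon e^{Y'}$. Here $\epsilon$ belongs to a finite set of elements over $\omega$ with $H_\epsilon$ quasi-split, and $Y'\in\fh_\epsilon(u')$.

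The classes $\delta$ that contribute to \eqref{eq:match} at $\gamma$ are those of the elements $s_ye^Y$. Here $y$ runs over a finite set that does not depend on $Y'$. Each $s_y$ lies in $\omega\cap G$, and $H_\epsilon$ underlies an endoscopic datum for $G_{s_y}$. The element $Y$ runs over the classes in $\fg_{s_y}$ that correspond to $Y'$. Finally, $\Delta(\gamma,s_ye^Y)$ is a constant multiple of the Lie-algebra transfer factor at $(Y',Y)$. The same description, applied to the pair $(H,H)$, enumerates the classes in the stable class of $\gamma$.

Now suppose that
\[
f\equiv\sum_s\iota_s(h_s)\qquad\text{and}\qquad f'\equiv\sum_{s'}\iota_{s'}(h'_{s'}),
\]
where $s\in G$ and $s'\in H$ run over the classes above $\omega$. Suppose that the orbital integrals of all the $h_s$ and $h'_{s'}$ are supported in the domains of radius $u'$. The orbital integral of $\iota_s(h_s)$ at $s_ye^Y$ is a fixed linear combination of orbital integrals at $Y$ of conjugates of $h_s$, and similarly for $H$.

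It follows that $f$ matches $f'$ if and only if, for each $\epsilon$, a certain function
\begin{equation}\label{eq:system}
\sum_ia_i\operatorname{Tr}_i(k_i)\in\Cc(\fh_\epsilon)
\end{equation}
has vanishing stable orbital integrals. Here each $k_i$ is one of the $h_s$ or $h'_{s'}$, transported by a fixed inner automorphism. Each $\operatorname{Tr}_i$ is a Lie-algebra transfer to $\fh_\epsilon$, and the $a_i$ are constants that do not depend on the functions.

Inner automorphisms commute with $h\mapsto h_\bb$. By Lemma \ref{lem:Lie}, so does each $\operatorname{Tr}_i$, and $h\mapsto h_\bb$ preserves the vanishing of stable orbital integrals. Thus, if the conditions \eqref{eq:system} hold for $(h_s,h'_{s'})$, then they hold for $((h_s)_\bb,(h'_{s'})_\bb)$.

Choose $u=u(\omega)$ so that $u\le u_s$ and $c_su\le u'$ for all $s$, and similarly for all $s'$. The given $f$ and $f'$ are of the above form, with $h_s$ and $h'_{s'}$ supported in the domains of radius $u$. By Corollary \ref{cor:local}, the truncated functions have orbital integrals supported in the domains of radius $u'$. Hence
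\[
\sum_s\iota_s((h_s)_\bb)\quad\text{matches}\quad\sum_{s'}\iota_{s'}((h'_{s'})_\bb).
\]
By \eqref{eq:radial}, these are equivalent to $E_\bb*f$ and $E_\bb^H*f'$.

Translation by $z\in A_G$ commutes with the projectors and multiplies $\Delta$ by a constant. This gives the last statement.
\end{proof}

\begin{thm}\label{thm:transfer}
For all sufficiently large $\rho$ and every $\rho$-ball $\bb$, if $f$ matches $f'$, then $E_\bb*f$ matches $E^H_\bb*f'$.
\end{thm}

\begin{proof}
We use induction on $\dim G$. Only finitely many pairs of groups arise, up to conjugacy, so one $\rho$ serves for all of them. We must check \eqref{eq:match} for $E_\bb*f$ and $E_\bb^H*f'$ at each strongly $G$-regular $\gamma$.

\emph{Suppose that the centralizer of $\gamma$ is not anisotropic modulo $A_G$.} Then $\gamma$ lies in a Levi subgroup $M'$ of $H$ that is endoscopic for a proper Levi subgroup $M^*$ of the quasi-split form of $G$. Let $P'$ be a parabolic subgroup of $H$ with Levi component $M'$.

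If $M^*$ corresponds to the Levi component $M$ of a parabolic subgroup $P\subset G$, then $f_P$ matches $f'_{P'}$. Both sides of \eqref{eq:match} at $\gamma$ are computed from the constant terms. So we conclude by \eqref{eq:constant} and induction.

If $M^*$ does not come from $G$, then the right-hand side of \eqref{eq:match} is an empty sum, and all stable orbital integrals of $f'_{P'}$ vanish. By \eqref{eq:constant} and induction for the pair $(M',M')$, so do those of $(E_\bb^H*f')_{P'}$.

\emph{Suppose that the centralizer of $\gamma$ is anisotropic modulo $A_G$.} Then $A_H=A_G$, so that $H^{\mathrm c}$ is the preimage of $G^{\mathrm c}$. All the elements in \eqref{eq:match} are elliptic. By Lemma \ref{lem:compact}, we may multiply $f$ and $f'$ by $1_{G^{\mathrm c}}$ and $1_{H^{\mathrm c}}$.

Cover $G^{\mathrm c}$ and $H^{\mathrm c}$ as in \S\ref{sec:cover}, using the radii $u(\omega)$ of Lemma \ref{lem:localmatch}. Restriction to $G(\omega,u(\omega))$ and $H(\omega,u(\omega))$ preserves matching. So $(f,f')$ is a finite sum of matching pairs to which that lemma applies. Modulo $A_G$, only a fixed finite set of classes $\omega$ occurs. Hence one $\rho$ suffices.
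\end{proof}

\section{Langlands parameters}\label{sec:param}

\subsection{From balls to parameters}

Enlarge $E$ whenever convenient. For large $r$, the group $I^r$ lies in $W_E$, and the reciprocity map carries it onto a unit group $\exp(\mathfrak p_E^m)$. The pairing
\[
(e^x,y)\mapsto\psi(\tr_{E/F}(xy))
\]
identifies the characters of this group with $E/\{y:|y|\le\rho(r)\}$. The radius $\rho(r)$ tends to infinity with $r$.

The lattice $\mathsf X$ is the cocharacter lattice of a maximal torus $\widehat T\subset\widehat G$. So each $X\in\mathsf X\otimes E$ gives a homomorphism $\tau_X\colon I^r\to\widehat T$. Two homomorphisms into $\widehat T$ are $\widehat G$-conjugate exactly when they are $W$-conjugate. Thus $\tau_X$ and $\tau_{X'}$ are conjugate exactly when $X$ and $X'$ lie in the same $\rho(r)$-ball.

\begin{defn}
For $\pi$ irreducible, let $\tau(\pi)$ be the class of $\tau_X$, where $X\in\mathsf X\otimes E$ represents a point of the $\rho(r)$-ball $\bb(\pi)$.
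\end{defn}

Let $\theta$ be a character of a torus $T$ split by $E$, with $\theta(e^Y)=\psi(\pair{X}{Y})$ on a fixed small lattice. The parameter of $\theta$ restricts on $W_E$ to that of $\theta\circ N_{E/F}$, and so restricts on $I^r$ to $\tau_X$.

A fixed $L$-embedding is given by a continuous cochain, which is trivial on $I^r$ for large $r$. So the maps on balls in \S\ref{sec:balls} agree with the maps on classes $\tau$ induced by $L$-embeddings.

\subsection{Discrete parameters}

A parameter $\varphi\colon W_F\times\SL_2(\mathbb C)\to{}^LG$ is \emph{discrete} if its centralizer in $\widehat G$ is finite modulo the centre.

\begin{lemma}\label{lem:jordan}
We may choose $E$ so that, for every discrete $\varphi$, there is a Levi subgroup $\widehat M\subset\widehat G$ that is normalized by $\varphi(W_F)$, contains $\varphi(\SL_2(\mathbb C))$, and satisfies $\varphi(W_E)\subset Z(\widehat M)^\circ$.
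\end{lemma}

\begin{proof}
The image $\Gamma$ of $\varphi(W_F)$ in the automorphism group of $\widehat G_{\mathrm{ad}}$ is finite, because a power of Frobenius centralizes $\varphi$. By Jordan's theorem, $\Gamma$ has an abelian normal subgroup $B\subset\widehat G_{\mathrm{ad}}$ of bounded index. The number of generators of $B$ is bounded too.

Centralizers of such abelian groups fall into finitely many conjugacy classes. Choose $k$ divisible by the number of components of each such centralizer, and of the centre of its identity component.

Let $B_i$ be the group of $k^{2i}$-th powers in $B$, and put $C_i=\Cent(B_i)^\circ$. Then $B_{i+1}\subset Z(C_i)^\circ$. The $C_i$ increase, so $C_i=C_{i+1}$ for some $i\le\dim G$. For this $i$,
\[
C_i\subset\Cent(Z(C_i)^\circ)\subset C_{i+1}=C_i .
\]
So $C_i$ is a Levi subgroup. It is normalized by $\Gamma$, and contains the image of $\SL_2(\mathbb C)$. Let $\widehat M$ be its preimage in $\widehat G$.

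The group $B_{i+1}$ has bounded index in $\Gamma$, and $Z(\widehat M)$ has boundedly many components. So a subgroup of bounded index in $W_F$ maps into $Z(\widehat M)^\circ$. Finally, $F$ has only finitely many extensions of bounded degree.
\end{proof}

\begin{prop}\label{prop:image}
For large $r$, the following conditions on a class $\tau$ of homomorphisms $I^r\to\widehat G$ are equivalent.
\begin{enumerate}[(i)]
\item $\tau=\tau_X$ for some $X$ in the Lie algebra of an elliptic maximal torus of $G$.
\item $\tau=\tau(\pi)$ for a unitary supercuspidal $\pi$.
\item $\tau=\tau(\pi)$ for a discrete-series $\pi$.
\item $\tau$ is the restriction of a discrete parameter.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\rho=\rho(r)$. Fix a radius $\rho_1$, independent of $r$, for which Proposition \ref{prop:induction} holds. We also require that Lemma \ref{lem:type} give a type $(\fj,X)$ of radius $\rho_1$ for each $X$ in each of a finite set of representative Cartan subalgebras.

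Assume (i), with $X\in\ft$. Moving $X$ within its $\rho$-ball along a regular direction in $\ft$, we may arrange that $|\alpha(X)|\ge\rho/c$ for every root $\alpha$. The fixed space of any $w\ne1$ in $W$ lies in a root hyperplane, so also $\|wX-X\|\ge\rho/c$.

\emph{(i) implies (ii).} Let $\pi$ be an irreducible representation containing the type $(\fj,X)$. Suppose that $\pi$ is not supercuspidal. By Proposition \ref{prop:induction}, the $\rho_1$-ball of $X$ then contains $\inv(X')$ for some $X'$ in a non-elliptic Cartan subalgebra $\ft'$. For large $r$, exactly one inner isomorphism $\ft'\to\ft$ over $\bar F$ carries $X'$ to within $\rho_1$ of $X$. Being unique, it is defined over $F$, which is absurd. So $\pi$ is supercuspidal, and an unramified twist makes it unitary. (Compare the existence proof in \cite{BP}.)

\emph{(ii) implies (iii).} This is clear.

\emph{(iii) implies (i).} A pseudo-coefficient of $\pi$ is non-zero at $1$. Its orbital integrals are $\overline{\Theta_\pi}$ on the elliptic set, and zero elsewhere. So $\Theta_\pi$ does not vanish identically on the elliptic set near $1$. Choose $h\in\Cc(\fg(u_1))$, supported on elliptic regular elements, with $\Theta_\pi(h)\ne0$.

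By Corollary \ref{cor:local}, $\hat h$ has a non-zero orbital integral at some regular element of $\fg[\bb(\pi)]$. All proper constant terms of $h$ vanish, hence so do those of $\hat h$. So this element is elliptic.

\emph{(i) implies (iv).} Choose a character $\theta$ of $T$ given by $X$ on a fixed small lattice. Compose its parameter with a fixed $L$-embedding ${}^LT\to{}^LG$ \cite[\S2.6]{LS87}. The result $\varphi$ restricts to $\tau_X$ on $I^r$. For a fixed large $r_1$, and $r$ much larger than $r_1$, every root of $\widehat T$ is non-trivial on $\varphi(I^{r_1})$. So the connected centralizer of $\varphi$ lies in the Galois-fixed part of $\widehat T$. It is therefore central, as $T$ is elliptic.

\emph{(iv) implies (i).} Let $\widehat M\supset\widehat T$ be as in Lemma \ref{lem:jordan}, and put $\widehat S=Z(\widehat M)^\circ$. Conjugation by $\varphi(W_F)$ gives a Galois action on the based root datum of $\widehat M$, and so defines a quasi-split group $M$ over $F$. Let $T$ be an elliptic maximal torus of $M$.

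The Galois action on $X^*(T)=\mathsf X$ differs from that for $G$ by a cocycle with values in $W$. So $T$ embeds in the quasi-split form of $G$ \cite{Ra}. The connected Galois-fixed part of $\widehat T$ is that of $\widehat S$. It centralizes $\varphi$, and so is central. Thus $T$ is elliptic in the quasi-split form, and therefore transfers to $G$ \cite[\S10]{Ko}.

On a fixed small unit group of $E$, the homomorphism $\varphi\colon W_E\to\widehat S$ is given by some $X\in X_*(\widehat S)\otimes E$. This element is unique modulo a fixed lattice. The homomorphism is Galois-equivariant, so $X$ differs from its average over $\operatorname{Gal}(E/F)$ by a bounded amount. For large $r$, we may replace $X$ by this average without changing $\tau_X$. Then $X$ is a Galois-fixed element of $X^*(T)\otimes E$, that is, an element of $\ft$.
\end{proof}

\subsection{The general linear group}

\begin{prop}\label{prop:GL}
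For $G=\GL_n$ and large $r$, the class $\tau(\pi)$ is the restriction of the Langlands parameter of $\pi$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:induction}, we may assume that $\pi$ is unitary and supercuspidal. Choose a tower $F=F_0\subset\dots\subset F_k=E$ of cyclic extensions of prime degree. Let $\pi_i$ be the base change of $\pi$ to $F_i$ \cite{AC}. Over $F_i$, use the trace form, the character $\psi\circ\tr_{F_i/F}$, and the absolute value extending that of $F$. All the balls $\bb(\pi_i)$ then lie in $\bar F^n/S_n$.

The Langlands correspondence is compatible with base change \cite{HT,He}. By Lemma \ref{lem:jordan}, $\pi_k$ is therefore a principal series, whose ball is given by Proposition \ref{prop:induction} and the case of tori. So it suffices to show that $\bb(\pi_i)=\bb(\pi_{i+1})$.

Let $s$ generate $\operatorname{Gal}(F_{i+1}/F_i)$, of order $d$. The twisted character $\widetilde\Theta$ of $\pi_{i+1}$ is locally integrable \cite{Cl}. For small regular $Y\in\mathfrak{gl}_n(F_i)$, Shintani's identity says that
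\[
\widetilde\Theta(se^Y)=\pm\Theta_{\pi_i}(e^{dY}).
\]
The proof of Proposition \ref{prop:family} applies to $s$, as an element of $\GL_n(F_{i+1})\rtimes\langle s\rangle$. Here $\fg_s=\mathfrak{gl}_n(F_i)$, and the weighted norms on $\fg$ are formed using the centralizer of $\ft$. That proof used only that $s$ fixes $X$, and that $\Ad(s)$ is bounded for these norms independently of $X$.

Hence the left-hand side pairs to zero with $h_\bb$ unless $\bb=\bb(\pi_{i+1})$, for all $h$ supported in a fixed small domain. The restriction to $\fg_s$ of the pairing over $F_{i+1}$ is $d$ times the pairing over $F_i$. So, by Corollary \ref{cor:local}, the right-hand side pairs to zero with $h_\bb$ unless $\bb=\bb(\pi_i)$. It does not vanish identically near $0$, so the two balls are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\rho=\rho(r)$. Part (a) follows from Propositions \ref{prop:induction} and \ref{prop:GL} and the case of tori. Part (b) is Proposition \ref{prop:finite}(b). Part (c) is Proposition \ref{prop:image}. Part (d) is Theorem \ref{thm:transfer}.
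\end{proof}

\section{Packets and levels}\label{sec:packets}

\begin{proof}[Proof of Corollary \ref{cor:packets}]
Fix one large $r$ for $G$ and for representatives of its finitely many classes of elliptic endoscopic groups. A packet is a non-empty set of irreducible, elliptic, tempered representations with given $\tau(\pi)$ and given central character on $A_G$. Its size is bounded by Proposition \ref{prop:finite}(a).

A function has vanishing stable orbital integrals exactly when it matches $0$ on the quasi-split form. By Theorem \ref{thm:main}(d), each $E_\tau$ preserves such functions. So do translations by $A_G$. Hence the components of a stable virtual character are stable.

Let $\pi$ be in the discrete series, with pseudo-coefficient $f_\pi$. We have $f_\pi(1)\ne0$, and evaluation at $1$ is a stable distribution. So some stable orbital integral of $f_\pi$ is non-zero. By \cite[\S6]{Ar96}, some stable, elliptic virtual character is non-zero on $f_\pi$, and therefore contains $\pi$. Its component in the packet of $\pi$ is stable. This proves (a).

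Let $\Theta'$ be a stable, elliptic virtual character supported in a packet of $H$, whose class $\tau'$ maps to $\tau$. By \cite[\S6]{Ar96}, its transfer $\Theta$ is an elliptic virtual character. If $f$ matches $f'$, then
\[
\Theta(E_\tau*f)=\Theta'(E_\tau^H*f')=\Theta'(f')=\Theta(f).
\]
So every constituent of $\Theta$ has class $\tau$. Transfer shifts the central character on $A_G$ by a fixed character. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:level}]
For large $n$, the pair $(\varpi^n\Lambda,0)$ is a type of radius $\rho=cq^n$. Its ball $\mathbf 0$ is the one about the origin. So every irreducible representation with a $K_n$-fixed vector has ball $\mathbf 0$, and $E_{\mathbf 0}*f=f$. Let $f'$ match $f$. By Theorem \ref{thm:transfer}, we may assume that $f'=E^H_{\mathbf 0}*f'$.

Let $\pi'$ be an irreducible representation of $H$ whose ball is $\mathbf 0$. It contains one of the types $(\fj,\xi)$ of Proposition \ref{prop:family}, taken with $s=1$ and $u=u_1$. Thus $R$ is fixed, and $|\xi|\le cq^n$. The weights $m_\alpha$ are at most $cq^{n/2}$. So there is an $n_0$, independent of $n$ and $\pi'$, such that $\varpi^{n+n_0}\Lambda'$ lies in $\fj$ and $\chi_\xi$ is trivial on $K'_{n+n_0}$. Hence $\pi'$ has a non-zero $K'_{n+n_0}$-fixed vector.

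Let $e$ be the idempotent attached to $K'_{n+n_0}$. We have shown that $e$ kills no simple module of $E^H_{\mathbf 0}*\Cc(H)$. So this algebra lies in the two-sided ideal generated by $e$, and we may write $f'=\sum_ia_i*e*b_i$. The function $\sum_ie*b_i*a_i*e$ has the same traces as $f'$, and so is equivalent to it. It is $K'_{n+n_0}$-bi-invariant and matches $f$.
\end{proof}

\end{document}
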